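\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\card}{{\rm card}}
\newcommand{\conv}{{\rm conv}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\pf}{\noindent{\bf Proof:}\quad}
\newcommand{\fin}{\hskip 2mm$\square$\vskip 2mm}

\begin{document}
\title{\Large\bf The discrete slicing problem and its extremal convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $\#K$ be the number of integer points in a convex body $K\subset\R^n$. For all large $n$ we determine the best constant in the slicing inequality $\#K\le c_n|K|^{1/n}\max_H\#(K\cap H)$. The only extremal bodies are the unimodular simplices and, in Koldobsky's centrally symmetric version of the problem, the unimodular cross-polytopes. We also find the optimal order of the constant in every codimension.
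\end{abstract}

\section{Introduction and statement of the main results.}

Let $K$ be a convex body in $\R^n$, of volume $|K|$, and let $\Cov(K)$ be the covariance matrix of the uniform probability on $K$. The {\em isotropy constant} of $K$ is the affine invariant
$$L_K=\frac{(\det\Cov(K))^{1/2n}}{|K|^{1/n}}$$
(see \cite{BGVV} for background). Bourgain's {\em Slicing Problem} asked for an absolute constant $C$ such that
$$|K|\le C\,|K|^{1/n}\max_H\vol_{n-1}(K\cap H),$$
where $H$ runs over the hyperplanes. This amounts to a dimension-free bound for $L_K$. After the estimates of Bourgain \cite{B} and Klartag \cite{K}, and many later ones, such a bound was obtained by Klartag and Lehec \cite{KL}. Kipp and Milman \cite{KM} give a short proof that $L_K<1/e$ when $K$ is centrally symmetric.

\noindent A finer question is to identify the extremal bodies. Necessary conditions were found by Campi, Colesanti and Gronchi \cite{CCG}, by Rademacher \cite{Ra}, and by Meyer and Reisner \cite{MR}, who ruled out even one boundary point of positive generalized curvature. According to the recent preprint \cite{O}, simplices are the only maximizers of $L_K$. Whether the cube is the maximizer among symmetric bodies is open, and we do not settle it. We answer instead both questions, the size of the constant and the extremal bodies, for the lattice version of the Slicing Problem.

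\noindent For $A\subset\R^n$ put $\#A=\card(A\cap\Z^n)$. In 2013 Koldobsky asked for the best constant $d_n$ such that
$$\#K\le d_n\,|K|^{1/n}\max_H\#(K\cap H)$$
for every origin-symmetric convex body $K$ whose integer points span $\R^n$, the maximum being over hyperplanes through $0$. The cross-polytope shows that $d_n\ge cn$. Alexander, Henk and Zvavitch \cite{AHZ} proved that $d_n\le C^n$, and obtained the order $n$ for unconditional bodies. Regev \cite{Re} obtained the order $n$ with $|K|^{1/(n-1)}$ in place of $|K|^{1/n}$, hence for bodies of volume at most $C^{n^2}$. The best general bound that we know of, due to Freyer and Henk \cite{FH}, is of order $n^3$ up to logarithmic factors.

\noindent Our main result gives the exact value of $d_n$ in high dimension, together with its analogue for arbitrary bodies.

\begin{theorem}\label{th-1}
There is an absolute constant $n_0$ such that the following holds for $n\ge n_0$.

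\noindent{\rm (a)} If $K\subset\R^n$ is a convex body whose integer points affinely span $\R^n$, then
$$\#K\le \frac{n+1}{n}\,(n!\,|K|)^{1/n}\,\max_H\#(K\cap H),$$
where $H$ runs over the affine hyperplanes. Equality holds if and only if $K$ is a lattice simplex of volume $1/n!$.

\noindent{\rm (b)} If $K\subset\R^n$ is an origin-symmetric convex body whose integer points span $\R^n$, then
$$\#K\le \frac{2n+1}{2n-1}\cdot\frac{(n!\,|K|)^{1/n}}{2}\,\max_H\#(K\cap H),$$
where $H$ runs over the hyperplanes through $0$. Equality holds if and only if $K=\conv(\pm x_1,\dots,\pm x_n)$ for a basis $x_1,\dots,x_n$ of $\Z^n$.
\end{theorem}

\noindent In particular $d_n\sim n/(2e)$. Some restriction on $n$ is necessary, since (b) fails for the hexagon $\conv(\pm e_1,\pm e_2,\pm(e_1+e_2))$. We have not computed $n_0$. For sections of codimension $k$, the constant $C^nn^k$ was obtained in \cite{AHZ}. We remove the exponential factor.

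\begin{theorem}\label{th-2}
There is an absolute constant $C$ such that, for all $1\le k<n$ and every origin-symmetric convex body $K\subset\R^n$ whose integer points span $\R^n$,
$$\#K\le (Cn)^k\,|K|^{k/n}\max_H\#(K\cap H),$$
where $H$ runs over the linear subspaces of codimension $k$.
\end{theorem}

\noindent This is optimal up to the value of $C$: for the cross-polytope the constant has to be at least $(n/2e)^k$.

\noindent The proof of Theorem~\ref{th-1} depends on the size of $K$. Section 2 contains the estimates for each range. Lemmas \ref{lem-1} to \ref{lem-4} lead to Proposition~\ref{prop-5}, which treats bodies of intermediate volume. Bodies of nearly minimal volume are described in Lemma~\ref{lem-6}. Very large symmetric bodies are treated in isotropic position in Proposition~\ref{prop-7}. There the factor $n$ improves to $\sqrt n\,L_K$ (Corollary~\ref{cor-8}), and this is where a bound for the isotropy constant is needed. Theorems \ref{th-1} and \ref{th-2} are proved in sections 3 and 4.

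\noindent Several ideas come from earlier work. Regev \cite{Re} finds the hyperplane by averaging over vectors of the dual lattice, drawn from a discrete Gaussian distribution. We average instead over differences of points in a translated ball, as in Blichfeldt's method \cite{Bl}. Lemma~\ref{lem-4} adapts the shortening of codes. The distinction between flat and thick bodies is used in \cite{FH}. Lemma~\ref{lem-6}(a) is a form of the known fact that lattice polytopes of small volume are pyramids (see \cite{N}).

\section{Notations and preliminary results.}

We write $|\cdot|$ also for the Euclidean norm, $B$ for the Euclidean unit ball, and $\kappa_d$ for its volume in $\R^d$. A lattice $\Gamma\subset\R^d$ has covolume $\det\Gamma$ and dual lattice $\Gamma^*$. We put $0^\perp=\R^d$. If a subspace $F$ is spanned by vectors of $\Gamma$, then the dual of $\Gamma\cap F$ is the orthogonal projection of $\Gamma^*$ on $F$, and
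\begin{equation}\label{eq-dual}
\det(\Gamma^*\cap F^\perp)=\det(\Gamma\cap F)/\det\Gamma .
\end{equation}
We use the following known results.
\begin{itemize}
\item[(F1)] A lattice $\Gamma$ of rank $j$ has a nonzero vector $w$ with $|w|^2\le\gamma_j(\det\Gamma)^{2/j}$, where $\gamma_j\le j$ (Minkowski) and $\gamma_j\le(1+o(1))\,j/(\pi e)$ as $j\to\infty$ \cite{Bl}.
\item[(F2)] For a lattice of rank $j$, the covering radius times the length of a shortest nonzero dual vector is at most $j/2$ \cite{Ban}.
\item[(F3)] If $B$ is the ellipsoid of least volume containing $K\subset\R^n$, then $|K|$ is at least the volume $\frac{(n+1)^{(n+1)/2}}{n!\,n^{n/2}}$ of the inscribed regular simplex. If moreover $K=-K$, then $|K|\ge2^n/n!$ \cite{Bar}.
\item[(F4)] If $K=-K\subset\R^n$ and $\Cov(K)$ is the identity, then $B\subset K\subset(n+1)B$ \cite{KLS}, and $\vol_{n-1}(K\cap H)\ge|K|/\sqrt{12}$ for every hyperplane $H$ through $0$ \cite{H}.
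\end{itemize}

\begin{definition}
A {\em configuration} in $\R^d$ is a pair $(\Gamma,\nu)$, where $\Gamma$ is a lattice of rank $d$ and $\nu$ is a probability measure on $\Gamma\cap B$ whose support $S$ spans $\R^d$. We put
$$\Delta=\frac1{\det\Gamma}\qquad\mbox{and}\qquad\|w\|^2=\int\langle w,x\rangle^2\,d\nu(x).$$
If $F\ne\R^d$ is spanned by points of $S$ (we allow $F=\{0\}$), then $D(F)$ denotes the covolume of $\Gamma^*\cap F^\perp$ in $F^\perp$ for the Euclidean norm $\sqrt d\,\|\cdot\|$.
\end{definition}

\begin{lemma}\label{lem-1}
Let $(\Gamma,\nu)$ be a configuration in $\R^d$, and let $F$ be a subspace of codimension $j\ge1$ spanned by points of $S$.

\noindent{\rm (i)} For $w\in\Gamma^*\setminus\{0\}$ one has $|w|\ge1$, $\|w\|\le|w|$ and $\nu(w^\perp)\ge1-\|w\|^2$.

\noindent{\rm (ii)} $\det\Gamma\le\det(\Gamma\cap F)\le1$. In particular $\Delta\ge1$.

\noindent{\rm (iii)} $D(F)\le\big(d\,(1-\nu(F))/j\big)^{j/2}\Delta$. In particular $D(\{0\})\le\Delta$.

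\noindent{\rm (iv)} For $s>0$, some $\|\cdot\|$-ball of radius $s$ contains at least $\kappa_d(\sqrt d\,s)^d/\Delta$ points of $\Gamma^*$.
\end{lemma}

\pf For $x\in S$, the number $\langle w,x\rangle$ is an integer of modulus at most $|w|$, and it is nonzero for some $x\in S$. This gives (i).

\noindent Hadamard's inequality gives $\det(\Gamma\cap F)\le1$. Adjoining to $\Gamma\cap F$ suitable $j$ points of $S$, we get a sublattice of $\Gamma$ of rank $d$ and of covolume at most $\det(\Gamma\cap F)$. This proves (ii).

\noindent By (\ref{eq-dual}) and (ii), $\det(\Gamma^*\cap F^\perp)\le\Delta$. The restriction of the form $d\|\cdot\|^2$ to $F^\perp$ has trace $d\int|P_{F^\perp}x|^2d\nu\le d(1-\nu(F))$. So (iii) follows from the arithmetic-geometric mean inequality.

\noindent Finally, as the center of the ball runs over a fundamental domain of $\Gamma^*$, the mean number of lattice points in it is $\kappa_d(\sqrt d\,s)^d/D(\{0\})$. This gives (iv).\fin

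\begin{lemma}\label{lem-2}
{\rm (a)} Let $K$ be as in Theorem~\ref{th-1}{\rm (a)}. Some invertible linear map takes $\Z^{n+1}$, with the uniform measure on $(K\cap\Z^n)\times\{1\}$, to a configuration in $\R^{n+1}$ with $\Delta\le n!\,|K|$.

\noindent{\rm (b)} Let $K$ be as in Theorem~\ref{th-1}{\rm (b)}. There is an invertible linear map $T$ with $TK\subset B$ and $1/\det(T\Z^n)\le 2^{-n}n!\,|K|$.
\end{lemma}

\pf (a) Let $z\mapsto Az+b$ take the ellipsoid of least volume containing $K$ to $B$. The linear map
$$(z,s)\mapsto\Big(\sqrt{\tfrac n{n+1}}\,(Az+sb),\ \tfrac s{\sqrt{n+1}}\Big)$$
takes $K\times\{1\}$ into the unit ball of $\R^{n+1}$. Its determinant has modulus $|\det A|\,n^{n/2}(n+1)^{-(n+1)/2}$, which is at least $1/(n!|K|)$ by (F3).

\noindent (b) Let $T$ take the ellipsoid of least volume containing $K$ to $B$, and apply (F3).\fin

\noindent For $u\ge0$ put
$$\Phi(u)=\max\Big\{1-2u,\ \ \frac58-\frac u2,\ \ \frac{3}{5\sqrt5}\Big(u+\frac1{12}\Big)^{-1/2}\Big\}.$$
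This function is convex and decreasing.

\begin{lemma}\label{lem-3}
Let $(\Gamma,\nu)$ be a configuration and let $A\subset\Gamma^*$ be a nonempty set contained in a $\|\cdot\|$-ball of radius $s$. If $w,w'$ are independent and uniform in $A$, then
$$\E\,\nu\big((w-w')^\perp\big)\ge\Phi(s^2).$$
Moreover, $m\,\Phi(m^2/17)\ge1.01$ for every $m\ge\sqrt e$.
\end{lemma}

\pf Let $Z,Z'$ be independent copies of an integer random variable of variance $u$. Put $Y=Z-Z'$ and $p=\Prob(Y=0)$. We first show that $p\ge\Phi(u)$.

\noindent One has $1-p\le\E Y^2=2u$. Next, $\Prob(Y\mbox{ odd})\le\frac12$ and $Y^2\ge4\cdot{\bf 1}_{Y\ne0}-3\cdot{\bf 1}_{Y\,{\rm odd}}$. Hence $2u\ge4(1-p)-\frac32$, that is, $p\ge\frac58-\frac u2$. Finally, let $f$ be the density of $Z-\E Z+U$, where $U$ is uniform on $[-\frac12,\frac12]$ and independent of $Z$. Then $\int f^2=p$, and $f$ has mean $0$ and variance $\tau^2=u+\frac1{12}$. For $g(t)=(5\tau^2-t^2)_+$ one has $\int fg\ge4\tau^2$ and $\int g^2=\frac{16}{15}(\sqrt5\,\tau)^5$. The Cauchy--Schwarz inequality gives $p\ge3/(5\sqrt5\,\tau)$.

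\noindent Now let $c$ be the center of the ball. For $x\in S$, the integer random variable $\langle w,x\rangle$ has variance $u(x)\le\E\langle w-c,x\rangle^2$, so that $\int u\,d\nu\le s^2$. By Jensen's inequality,
$$\E\,\nu\big((w-w')^\perp\big)\ge\int\Phi(u(x))\,d\nu(x)\ge\Phi(s^2).$$

\noindent For the last assertion we use the three terms of $\Phi$ in turn. The concave function $m-2m^3/17$ exceeds $1.05$ at $\sqrt e$ and at $2$. The concave function $5m/8-m^3/34$ exceeds $1.014$ at $2$ and at $3$. For $m\ge3$, the third term gives $\big(\frac{125}{153}+\frac{125}{108m^2}\big)^{-1/2}>1.02$.\fin

\noindent Lemma~\ref{lem-3} is too weak when $\Delta^{1/d}$ is close to $1$. In that range we first pass to a dual sublattice of small rank.

\begin{lemma}\label{lem-4}
Let $(\Gamma,\nu)$ be a configuration in $\R^d$. For every $1\le j\le d$ there is a subspace $F_j$ of codimension $j$, spanned by points of $S$, with $D(F_j)\le\sqrt e\,\Delta$.
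\end{lemma}

\pf Take $F_d=\{0\}$. Suppose that $F=F_j$ has been found, with $j\ge2$. We shall put $F_{j-1}=F+\R x$ for some $x\in S\setminus F$.

\noindent If $1-\nu(F)<j/d$, then any such $x$ will do. Indeed, Lemma~\ref{lem-1}(iii) gives
$$D(F_{j-1})\le\Big(\frac j{j-1}\Big)^{(j-1)/2}\Delta\le\sqrt e\,\Delta .$$

\noindent Suppose that $1-\nu(F)\ge j/d$. Let $u_1,\dots,u_j$ be a basis of $F^\perp$ which is orthonormal for $\sqrt d\,\|\cdot\|$, and put $|x|_*^2=\sum_i\langle u_i,x\rangle^2$. Then $\int|x|_*^2\,d\nu=j/d$, so there is $x\in S\setminus F$ with $|x|_*\le1$. The functional $\langle\cdot,x\rangle$ on $F^\perp$ is nonzero, has norm $|x|_*$, and takes integer values on $\Gamma^*\cap F^\perp$. Its kernel in this lattice therefore has covolume at most $|x|_*D(F)$. Thus $D(F_{j-1})\le D(F)$.\fin

\begin{proposition}\label{prop-5}
There are absolute constants $V_0>1$ and $d_0$ with the following property. Let $(\Gamma,\nu)$ be a configuration in $\R^d$, $d\ge d_0$, and let $V\ge\max(\Delta,V_0)$. Then some $w\in\Gamma^*\setminus\{0\}$ satisfies
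$$\nu(w^\perp)>V^{-1/(d-1)}.$$
If $V\le d^{7d}$, then some $w\in\Gamma^*\setminus\{0\}$ satisfies $\nu(w^\perp)>V^{-1/d}$.
\end{proposition}

\pf Suppose first that $V\le e^{d/2}$. Put $j=\lfloor2\log V\rfloor$, so that $1\le j\le d$ if $V_0\ge\sqrt e$. By Lemma~\ref{lem-4} and (F1), there is $w\in\Gamma^*\setminus\{0\}$ with
$$d\,\|w\|^2\le\gamma_j(\sqrt e\,V)^{2/j}\le\gamma_j\,e^{1+2/j}.$$
As $V\to\infty$, the right hand side is at most $(2/\pi+o(1))\log V$, where $o(1)$ does not depend on $d$. We fix $V_0$ so that it is at most $\frac23\log V$ for all $V\ge V_0$. Put $\mu=\frac1d\log V\in(0,\frac12]$. By Lemma~\ref{lem-1}(i),
$$\nu(w^\perp)\ge1-\tfrac23\mu>1-\mu+\tfrac12\mu^2\ge e^{-\mu}=V^{-1/d}.$$
This gives both assertions.

\noindent Suppose now that $V>e^{d/2}$. Put $m=V^{1/(d-1)}$ for the first assertion and $m=V^{1/d}$ for the second. In both cases $m\ge\sqrt e$. By Lemma~\ref{lem-1}(iv), some $\|\cdot\|$-ball of radius $m/\sqrt{17}$ contains a set $A\subset\Gamma^*$ with
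$$\card A\ge\beta_d\,\frac{m^d}V,\qquad\mbox{where }\beta_d=\kappa_d\Big(\frac d{17}\Big)^{d/2}.$$
Since $d\,\kappa_d^{2/d}\to2\pi e>17$, the sequence $\beta_d$ grows exponentially. We fix $d_0$ so that $\beta_d\ge200\,d^7$ for $d\ge d_0$. In the first case $m^d/V=m$. In the second, $m^d/V=1$ and $m\le d^7$. So in both cases $\card A\ge200\,m$. Separating the event $w=w'$ in Lemma~\ref{lem-3}, we get
$$\sup_{w\in\Gamma^*\setminus\{0\}}\nu(w^\perp)\ge\frac{1.01}m-\frac1{\card A}>\frac1m .$$
This completes the proof.\fin

\noindent The next lemma shows that, when the volume is close to its minimum, almost all the integer points lie in one hyperplane.

\begin{lemma}\label{lem-6}
{\rm (a)} Let $K$ be as in Theorem~\ref{th-1}{\rm (a)} and $V=n!\,|K|$. If $n\ge2V^2$, then some affine hyperplane contains all the integer points of $K$ except one.

\noindent{\rm (b)} Let $K$ be as in Theorem~\ref{th-1}{\rm (b)} and $V=2^{-n}n!\,|K|$. If $n>15V^3$, then some hyperplane through $0$ contains all the integer points of $K$ except one pair $\pm x$.
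\end{lemma}

\pf Put $S=K\cap\Z^n$.

\noindent (a) The polytope $\conv\,S$ has a triangulation with at least $\card S-n$ lattice simplices, obtained by inserting the points one at a time. Hence $\card S\le V+n$. Choose affinely independent $x_0,\dots,x_n\in S$, and let $q/n!$ be the volume of their convex hull. The barycentric coordinates $a_0,\dots,a_n$ of a point $y\in S$ lie in $q^{-1}\Z$. The volume of $\conv(x_0,\dots,x_n,y)$ is $\frac q{n!}\sum_i(a_i)_+$, so that $\sum_i|a_i|\le2V/q$. Thus at most $2V$ of the $a_i$ are nonzero. There are at most $V-1$ points of $S$ besides the $x_i$, and $2V(V-1)<n+1$. So for some $i$ the coordinate $a_i$ vanishes on $S\setminus\{x_i\}$.

\noindent (b) Choose $x_1,\dots,x_n\in S$ maximizing $q=|\det(x_1,\dots,x_n)|$, and change coordinates so that $x_i=e_i$. Then $K$ contains the standard cross-polytope $C$, and $|K|/|C|=V/q$. The new lattice contains $\Z^n$ with index $q\le V$. By the maximality of $q$, the coordinates of the points of $S$ lie in $[-1,1]\cap q^{-1}\Z$.

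\noindent Let $\eps$ be uniform in $\{-1,1\}^n$. The mixed volume of $n-1$ copies of $C$ and one copy of $K$ equals $|C|\,\E\max_{y\in K}\langle\eps,y\rangle$, and it is at most $|K|$. With Khintchine's inequality we get, for $a\in S$,
$$V/q\ge\E|\langle\eps,a\rangle|\ge|a|/\sqrt3 .$$
Hence every $a\in S$ has at most $3V^2$ nonzero coordinates. Let $J$ be the set of indices $i$ such that $a_i\notin\Z$ for some $a\in S$. The points of $S$ fall into at most $q$ classes modulo $\Z^n$, so $\card J\le3V^3$.

\noindent Suppose that the conclusion fails. Then for each $i\notin J$ there is a point $e_i+b_i\in S$ such that $b_i\ne0$ and the $i$-th coordinate of $b_i$ is zero. In particular $\|b_i\|_\infty\ge1/q$. Join two indices $i,i'\notin J$ if $i'$ is in the support of $b_i$ or $i$ is in the support of $b_{i'}$. This graph has average degree at most $2(3V^2-1)$. By Tur\'an's theorem it has an independent set $I$ of size
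$$t\ge\frac{n-3V^3}{6V^2}>2V .$$
The vectors $b_i$, $i\in I$, lie in $\R^{I^c}$. Put $l=n-t$ and let $C'$ be the standard cross-polytope of $\R^{I^c}$.

\noindent Let $z\in\R^I$ with $r=1-\|z\|_1>0$. By convexity, the fiber of $K$ over $z$ contains $rC'+\sum_{i\in I}[0,z_ib_i]$. For every $b\in\R^{I^c}$,
$$\vol_l(rC'+[0,b])-\vol_l(rC')=\frac{(2r)^{l-1}}{(l-1)!}\,\E|\langle\eps,b\rangle|\ge\frac{(2r)^{l-1}}{(l-1)!}\,\|b\|_\infty .$$
Since mixed volumes are nonnegative, the fiber has volume at least
$$\vol_l(rC')+\frac{(2r)^{l-1}}{q\,(l-1)!}\sum_{i\in I}|z_i| .$$
We integrate over $z$, using $\int_{\|z\|_1<1}|z_i|\,r^{l-1}dz=2^t(l-1)!/n!$. This gives $|K|\ge|C|\,(1+\frac t{2q})$. Hence $V\ge q+t/2>V$, a contradiction.\fin

\noindent For very large bodies the integer points can be counted by means of volumes, and the isotropic position becomes the natural one.

\begin{proposition}\label{prop-7}
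Let $K$ be an origin-symmetric convex body and $\Gamma$ a lattice in $\R^n$, $n\ge2$. Put $S=K\cap\Gamma$ and $\sigma(w)=\langle\Cov(K)w,w\rangle^{1/2}$. Let $w_1$ minimize $\sigma$ on $\Gamma^*\setminus\{0\}$. Then
\begin{equation}\label{eq-sigma}
\sigma(w_1)\le\sqrt n\,(\det\Cov(K))^{1/2n}(\det\Gamma)^{-1/n},
\end{equation}
and at least one of the following holds:

\noindent{\rm (A)} $\card S\le13\,n^6\,\card(S\cap w^\perp)$ for some $w\in\Gamma^*\setminus\{0\}$;

\noindent{\rm (B)} $\card S\le3\big(1+\sqrt{12}\,\sigma(w_1)\big)\,\card(S\cap w_1^\perp)$.
\end{proposition}

\pf The statement is invariant under linear maps, so we may assume that $\Cov(K)$ is the identity. Then $\sigma=|\cdot|$, and (\ref{eq-sigma}) is (F1). Put $H=w_1^\perp$ and $\Gamma_0=\Gamma\cap H$. Let $\lambda$ be the length of a shortest nonzero vector of $\Gamma_0^*=P_H\Gamma^*$.

\noindent Suppose that $\lambda<n^2$. Lift a shortest vector to $w_2\in\Gamma^*$ with $|w_2|^2\le\lambda^2+|w_1|^2/4$. Since $|w_1|\le|w_2|$, both vectors have length at most $2\lambda/\sqrt3$. By (F4), for $x\in S$ the integers $\alpha=\langle w_1,x\rangle$ and $\beta=\langle w_2,x\rangle$ have modulus at most $\sqrt3\,n^3$. The point $x$ lies in the hyperplane $(\beta w_1-\alpha w_2)^\perp$ if $(\alpha,\beta)\ne(0,0)$, and in $H$ otherwise. So $S$ is covered by at most $(2\sqrt3\,n^3+1)^2\le13n^6$ such hyperplanes, and (A) holds.

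\noindent Suppose that $\lambda\ge n^2$, and put $\eta=1/(2n)$. By (F2) and (F4), the Voronoi cell of $\Gamma_0$ in $H$ is contained in $\eta B\subset\eta K$. The cells centered at the points of $S\cap H$ therefore cover $(1-\eta)K\cap H$, whence
$$\card(S\cap H)\det\Gamma_0\ge(1-\eta)^{n-1}\vol_{n-1}(K\cap H).$$
Let $g(t)$ be the $(n-1)$-volume of $(1+\eta)K\cap\{\langle w_1,\cdot\rangle=t\}$. The cells centered at the points of $S$ in the layer $\{\langle w_1,\cdot\rangle=j\}$ do not overlap and lie in $(1+\eta)K$. Since $g$ is even and nonincreasing on $[0,\infty)$,
$$\card S\cdot\det\Gamma_0\le\sum_{j\in\Z}g(j)\le g(0)+\int g\le(1+\eta)^n\big(\vol_{n-1}(K\cap H)+|w_1|\,|K|\big).$$
Now (B) follows from (F4) and $\big(\frac{1+\eta}{1-\eta}\big)^n\le3$.\fin

\noindent Taking $\Gamma=\Z^n$, we get:

\begin{corollary}\label{cor-8}
For every origin-symmetric convex body $K\subset\R^n$, $n\ge2$, there is a hyperplane $H$ through $0$ such that
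$$\#K\le\big(13\,n^6+11\sqrt n\,L_K\,|K|^{1/n}\big)\,\#(K\cap H).$$
\end{corollary}

\section{Proof of Theorem~\ref{th-1}.}

Let $V_0$ and $d_0$ be given by Proposition~\ref{prop-5}. We take $n\ge d_0$ with $n>15V_0^3$, and we impose one more condition on $n$ at the end. In both parts, $R$ denotes the ratio $\#K/\max_H\#(K\cap H)$.

\vskip 2mm\noindent
{\bf (a)} Put $V=n!\,|K|$. Since $K$ contains a lattice simplex, $V\ge1$, and $V=1$ if and only if $K$ is a lattice simplex of volume $1/n!$. Such a simplex has $n+1$ integer points and $R=\frac{n+1}n$, so it gives equality.

\noindent If $V\le V_0$, then Lemma~\ref{lem-6}(a) and $\#K\ge n+1$ give
$$R\le\frac{\#K}{\#K-1}\le\frac{n+1}n\le\frac{n+1}n\,V^{1/n}.$$
The last inequality is strict unless $V=1$.

\noindent If $V>V_0$, apply Proposition~\ref{prop-5}, with $d=n+1$, to the configuration of Lemma~\ref{lem-2}(a). We get a nonzero affine function which vanishes on more than $V^{-1/n}\#K$ integer points of $K$. Its zero set is a hyperplane, so $R<V^{1/n}$.

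\vskip 2mm\noindent
{\bf (b)} Put $V=2^{-n}n!\,|K|$ and $m=V^{1/n}$. We have to show that $R\le\frac{2n+1}{2n-1}\,m$. Since $K$ contains a lattice cross-polytope, $V\ge1$, and $V=1$ if and only if $K=\conv(\pm x_1,\dots,\pm x_n)$ for a basis of $\Z^n$. Such a body has $2n+1$ integer points and $R=\frac{2n+1}{2n-1}$, so it gives equality. We distinguish three cases.

\vskip 1mm\noindent
{\bf 1)} $V\le V_0$. By Lemma~\ref{lem-6}(b) and $\#K\ge2n+1$,
$$R\le\frac{\#K}{\#K-2}\le\frac{2n+1}{2n-1}\le\frac{2n+1}{2n-1}\,m,$$
and the last inequality is strict unless $V=1$.

\vskip 1mm\noindent
{\bf 2)} $V_0<V\le n^{7n}$. Let $T$ be given by Lemma~\ref{lem-2}(b). The lattice $T\Z^n$, with the uniform measure on $T(K\cap\Z^n)$, is a configuration with $\Delta\le V$. The second assertion of Proposition~\ref{prop-5} gives $R<m$.

\vskip 1mm\noindent
{\bf 3)} $m>n^7$. Since $|K|^{1/n}=2m/(n!)^{1/n}\le2em/n$, Corollary~\ref{cor-8} gives
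$$R\le\Big(\frac{13}n+\frac{60\,L_K}{\sqrt n}\Big)\,m .$$
By \cite{KL}, $L_K$ is bounded by an absolute constant (the estimate $L_K\le Cn^{1/4}$ of \cite{K} would suffice). So $R<m$ as soon as $n$ exceeds an absolute constant.\fin

\section{Proof of Theorem~\ref{th-2}.}

We intersect with one hyperplane at a time. The difficulty is that a section may be denser in lattice points than the body itself. The following lemma shows that the hyperplane can be chosen so that the loss of points pays for this.

\begin{lemma}\label{lem-9}
There is an absolute constant $C_0\ge1$ with the following property. Let $K\subset B$ be an origin-symmetric convex body in $\R^n$, $n\ge2$. Let $\Gamma$ be a lattice such that $S=K\cap\Gamma$ spans $\R^n$, and put $\delta=(\det\Gamma)^{-1/n}$. Then some primitive vector $w\in\Gamma^*$ satisfies
$$\card S\le C_0\sqrt{\delta\min(\delta,|w|)}\ \card(S\cap w^\perp).$$
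\end{lemma}

\pf Let $\nu$ be uniform on $S$, so that $(\Gamma,\nu)$ is a configuration. By Lemma~\ref{lem-1}, $\delta\ge1$ and $|w|\ge1$ for all $w\in\Gamma^*\setminus\{0\}$.

\noindent Suppose first that $\delta\ge n^{12}$, and apply Proposition~\ref{prop-7}. In case (A) we are done, because $13n^6\le13\sqrt\delta$. Since $K\subset B$, the trace of $\Cov(K)$ is at most $1$. Hence $\sigma(w_1)\le|w_1|$, and (\ref{eq-sigma}) gives $\sigma(w_1)\le\delta$. So in case (B) the ratio $\card S/\card(S\cap w_1^\perp)$ is at most $14\min(\delta,|w_1|)$.

\noindent Suppose now that $\delta<n^{12}$. The parallelepiped spanned by $n$ independent points of $S$ contains a fundamental domain of $\Gamma$, so $\card S\le\kappa_n(n+1)^n\delta^n$. This settles any bounded range of dimensions, and we may assume that $n$ is large. By Lemma~\ref{lem-1}(i), we may also assume that $\|w\|\ge\frac12$ for all $w\in\Gamma^*\setminus\{0\}$.

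\noindent Let $J$ be the least integer with $2^{-J}\delta<1$, so that $1\le J\le12\log_2n+1$. For $0\le j\le J$ put
$$A_j=\{w\in\Gamma^*:\ |w|\le2^{-j}\delta\}.$$
Then $A_J=\{0\}$. By Lemma~\ref{lem-1}(iv) and $\kappa_nn^{n/2}\ge2^n$, there is a set $A_{-1}\subset\Gamma^*$ of at least $2^n$ points in a $\|\cdot\|$-ball of radius $\delta$. Hence for some $0\le j\le J$,
$$\card A_{j-1}\ge2^{n/(J+1)}\,\card A_j .$$
Put $t=2^{-j}\delta\in[\frac12,\delta]$. The set $A_{j-1}$ lies in a $\|\cdot\|$-ball of radius $2t$. For $w,w'$ independent and uniform in $A_{j-1}$, Lemma~\ref{lem-3} gives
$$\E\,\nu\big((w-w')^\perp\big)\ge\Phi(4t^2)\ge\frac1{8t}.$$
Call the pair $(w,w')$ bad if $w-w'\in\Z u$ for some $u\in A_j$. Since $\|w-w'\|\le4t$, for given $w$ and $u$ there are at most $16t+1\le18t$ such points $w'$. So the probability of a bad pair is at most $18t\cdot2^{-n/(J+1)}$. For large $n$ this is less than $1/(16t)$, because $t\le n^{12}$. Therefore some pair which is not bad satisfies $\nu((w-w')^\perp)\ge1/(16t)$. A primitive vector $u$ on the line $\R(w-w')$ is not in $A_j$, so $|u|>t$. Thus $1/\nu(u^\perp)\le16\min(\delta,|u|)$.\fin

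\noindent{\bf The case $k\le n/2$.} In the setting of Lemma~\ref{lem-9}, we claim that some subspace $H$ of codimension $k$ satisfies
\begin{equation}\label{eq-ind}
\card S\le(C_0\delta)^k\,\card(S\cap H).
\end{equation}
By Lemma~\ref{lem-2}(b), we can reduce to this setting with $\delta\le\frac12(n!\,|K|)^{1/n}\le\frac n2|K|^{1/n}$. So (\ref{eq-ind}) gives the theorem for these $k$.

\noindent We prove (\ref{eq-ind}) by induction on $k$. Let $w$ be given by Lemma~\ref{lem-9}, and put $t=\min(\delta,|w|)$. Let $F$ be the span of $S\cap w^\perp$ and $j\ge1$ its codimension. Then
$$\card S\le C_0\sqrt{\delta t}\ \card(S\cap F).$$
If $j\ge k$, which includes the case $k=1$, any $H$ of codimension $k$ containing $F$ satisfies (\ref{eq-ind}).

\noindent If $j<k$, then $k-j\le(n-j)/2$. So the induction hypothesis applies to $K\cap F$, with codimension $k-j$ and with $\delta_F=\det(\Gamma\cap F)^{-1/(n-j)}$. It remains to check that
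$$\sqrt{\delta t}\ \delta_F^{\,k-j}\le\delta^k .$$
If $j=1$, then $\delta_F^{\,n-1}=\delta^n/|w|\le\delta^n/t$ by (\ref{eq-dual}). Hence
$$\delta_F^{\,k-1}\le\delta^{k-1}(\delta/t)^{\frac{k-1}{n-1}}\le\delta^{k-1}(\delta/t)^{1/2},$$
as required. If $j\ge2$, then $\delta_F^{\,n-j}\le\delta^n$ by Lemma~\ref{lem-1}(ii). Also $n(k-j)\le(k-1)(n-j)$, because $j(n-k+1)\ge n$. Hence $\delta_F^{\,k-j}\le\delta^{k-1}$, and $\sqrt{\delta t}\le\delta$. This proves (\ref{eq-ind}).

\vskip 2mm\noindent{\bf The case $k>n/2$.} Here a factor $C^n$ is harmless, so the result is contained in \cite{AHZ}. We include the short argument. Let $w_1,\dots,w_n\in\Z^n$ be independent vectors realizing the successive minima $W_1\le\dots\le W_n$ of the polar body $K^\circ$. Since the integer points of $K$ span $\R^n$, we have $W_1\ge1$. Minkowski's second theorem and the Bourgain--Milman inequality $|K|\,|K^\circ|\ge(c/n)^n$ \cite{BM} give
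$$\prod_{i\le k}W_i\le\Big(\frac{2^n}{|K^\circ|}\Big)^{k/n}\le\Big(\frac{2n}c\Big)^k|K|^{k/n}.$$
Put $H=\{w_1,\dots,w_k\}^\perp$. The integer points of $K$ lie in at most $\prod_{i\le k}(2W_i+1)\le3^k\prod_{i\le k}W_i$ translates of $H$. In each translate they fall into at most $2^{n-k}$ classes modulo $2(\Z^n\cap H)$. If $x_0$ is a point of one class, the map $x\mapsto(x-x_0)/2$ sends that class injectively into $K\cap H\cap\Z^n$. Since $2^{n-k}\le2^k$, we obtain
$$\#K\le\Big(\frac{12\,n}c\Big)^k|K|^{k/n}\,\#(K\cap H).$$
This completes the proof.\fin

\end{document}
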